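\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}

\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\nm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Inner functions in Besov spaces of the unit ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical Besov smoothness of inner functions in the unit ball of $\C^n$ is shown to be
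of order $1/n$, up to a factor $\log^2 n$. In $\C^2$, where the smoothness never exceeds $1/2$,
an explicit inner function reaches every exponent below $6/13$. We also construct H\"older
continuous holomorphic functions which attain their maximum modulus on most of the sphere.
\end{abstract}

\maketitle

\section{Introduction}

Let $\H(\BB)$ be the space of holomorphic functions in the unit ball $\BB=\BB_n$ of $\C^n$,
and let $\sigma$ be the normalized surface measure on the sphere $S=\partial\BB$. We write $\D=\BB_1$.
A bounded function $f\in\H(\BB)$ is inner if its radial limits have modulus one almost
everywhere (a.e.) on $S$. This paper asks which spaces of smooth functions contain
non-constant inner functions.

In the disc the answer is known in great detail, beginning with the work of Ahern and Clark
\cite{A1979,AC1974,AJ1984}. Finite Blaschke products are analytic across the circle, and no other
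inner function lies in a M\"obius invariant Besov space \cite{K1984}. Gr\"ohn and Nicolau
\cite{GN2014} described the first step beyond this threshold: passing to the weak Besov spaces admits
the exponential Blaschke products, and nothing else.

For $n\geq 2$ there is no counterpart of a finite Blaschke product, and the first task is to locate the
threshold. Non-constant inner functions were constructed by Aleksandrov \cite{Al1982} and
L{\o}w \cite{Lo1982}, see also \cite{HS1982}. Their gradients are never square integrable, by a theorem of
Bedford and Taylor \cite{BT1980}, and the work of Tamm \cite{T1982} limits their smoothness in the
mean square sense to $1/4$ of a derivative. In the same spirit, Henkin proved that a
non-constant holomorphic function which is H\"older continuous of order greater than $1/2$ attains
its maximum modulus only on a null set. On the constructive side, gradients of inner functions were studied by
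Dupain \cite{Du1986}, and there are non-constant functions in the ball algebra whose maximum modulus sets
have almost full measure. We refer to \cite{Al1994,R1986} for accounts of these results.

The obstructions just mentioned do not depend on $n$, while the constants in the classical constructions
deteriorate exponentially with $n$. We show that the critical exponent is $n^{-1+o(1)}$. For $n=2$, we
locate the largest possible Besov smoothness between $6/13$ and $1/2$.

\subsection{Notation}

For $0<p<\infty$ and $0<s<1$, the Besov space $\B^p_s$, often denoted by $B^s_{p,\infty}$, consists of
those $f\in\H(\BB)$ for which
\begin{equation*}
  \sup_{0<r<1}\,(1-r)^{1-s}\left(\int_S\abs{\nabla f(r\zeta)}^p\,d\sigma(\zeta)\right)^{1/p}<\infty .
\end{equation*}
Here $\nabla f=(\partial_1f,\dotsc,\partial_nf)$. For a holomorphic function $f:\BB\to\D$ we put
\begin{equation*}
  I_p(r,f)=\int_S\big(1-\abs{f(r\zeta)}^2\big)^p\,d\sigma(\zeta).
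\end{equation*}

The invariant Laplacian and the length of the invariant gradient are normalized by
\begin{align*}
  \Delta u&=(1-\abs{z}^2)\sum_{j,k}(\delta_{jk}-z_j\overline z_k)\,\partial_j\overline\partial_k u,\\
  \abs{\widetilde\nabla u}^2&=(1-\abs{z}^2)\Big(\sum_j\abs{\partial_ju}^2-\Big|\sum_jz_j\partial_ju\Big|^2\Big);
\end{align*}
see \cite[Chapter~4]{R1980}. For $n=1$ we obtain the Laplacian $\Delta_\D$ of the hyperbolic plane of curvature $-1$.
If $f:\BB\to\D$ is holomorphic, then $\abs{Df}=\abs{\widetilde\nabla f}/(1-\abs f^2)$ is invariant
under the automorphisms of $\BB$ and $\D$. The Schwarz lemma and the chain rule give
\begin{equation}\label{eq:chain}
  \abs{Df}\leq1,\qquad \Delta(\psi\circ f)=\abs{Df}^2\,(\Delta_\D\psi)\circ f,\quad \psi\in C^2(\D).
\end{equation}
In particular,
\begin{equation}\label{eq:pick}
  \abs{\nabla f(z)}\leq\frac{1-\abs{f(z)}^2}{1-\abs z^2},\quad z\in\BB.
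\end{equation}

We use two forms of Harnack's inequality. Let $U$ be positive and pluriharmonic in $R\BB$, where $R=1+1/N$.
Then $U(z)/U(z')\leq(1+\varrho)/(1-\varrho)\leq4/(1-\varrho^2)$, where $\varrho$ is the pseudo-hyperbolic
distance between $z/R$ and $z'/R$. Hence, for $\zeta,\eta\in S$,
\begin{align}
  U(\zeta)&\leq4\big(1+N\abs{1-\ip\zeta\eta}\big)^2\,U(\eta),\label{eq:h1}\\
  U(a\zeta)&\leq\frac{(R-a)(R+b)}{(R+a)(R-b)}\,U(b\zeta),\quad 0\leq a\leq b<R.\label{eq:h2}
\end{align}

\subsection{Polynomials under a weight}

Ryll and Wojtaszczyk \cite{RW1983} found homogeneous polynomials $P$ of every degree with
$\nm P_{L^2(\sigma)}\geq\sqrt\pi\,2^{-n}\sup_S\abs P$. Our constructions need a weighted version of
this fact in which all losses are polynomial in $n$. For $n\geq2$ we fix
\begin{equation*}
  A=10^{12}n^5,\qquad \kappa=\frac1{300\,n\log n}.
\end{equation*}

\begin{proposition}\label{prop:weight}
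Let $n\geq2$ and $N\in\N$. Suppose that $V$ is a positive continuous function on $S$ such that
\begin{equation}\label{eq:weight}
  V(\zeta)\leq4\big(1+N\abs{1-\ip\zeta\eta}\big)^2\,V(\eta),\quad\zeta,\eta\in S.
\end{equation}
Then there is a random holomorphic polynomial $Q$ with the following properties:
\begin{enumerate}
\item[(i)] all monomials of $Q$ have degree between $N$ and $AN$, and $\abs Q\leq V$ on $S$;
\item[(ii)] $e^{it}Q$ has the same distribution as $Q$ for every $t\in\R$;
\item[(iii)] $\E\abs{Q(\zeta)}^2\geq2^{-20}\kappa\,V(\zeta)^2$ for every $\zeta\in S$.
\end{enumerate}
\end{proposition}

\subsection{Derivatives of inner functions}

Define the critical exponent
\begin{equation*}
  s_n(p)=\sup\big\{s\in(0,1):\text{$\B^p_s$ contains a non-constant inner function}\big\},
\end{equation*}
and let $\gamma_n=(n-\sqrt{n^2-1})/2$. Thus $\gamma_n(n-\gamma_n)=1/4$, $\gamma_n\leq 1/(2n)$, and $4n\gamma_n\to1$.
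The main theorem determines $s_n(p)$ up to a logarithmic factor, uniformly in $n$ and $p$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, with $\alpha_n=c/(n\log^2n)$,
\begin{equation}\label{eq:main}
  \alpha_n\leq\max\{1,2p\}\,s_n(p)\leq\frac1n,\quad n\geq2,\quad0<p<\infty.
\end{equation}
Moreover, the following statements hold for $n\geq2$.
\begin{enumerate}
\item[(i)] Every holomorphic function $\BB\to\D$ is a locally uniform limit of non-constant inner
functions $f$ with $I_{1/2}(r,f)=O\big((1-r)^{\alpha_n/2}\big)$.
\item[(ii)] If $f:\BB\to\D$ is holomorphic and $\gamma>\gamma_n$, then there is $\rho<1$ such that
\begin{equation*}
  \inf_{0<r<1}\,(1-r)^{-\gamma}\,\sigma\big(\{\zeta\in S:\abs{f(r\zeta)}<\rho\}\big)>0 .
\end{equation*}
\item[(iii)] Non-constant inner functions with $\abs{\nabla f}\in L^p(\BB)$ exist for $p<1+\alpha_n/2$,
and do not exist for $p>1+\gamma_n$.
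\end{enumerate}
\end{theorem}

For instance, the exponent $2$ of Bedford and Taylor can be replaced by $1.134$ in $\C^2$. The critical
Sobolev exponent is greater than one in every dimension, and tends to one as $n\to\infty$.

The constant $c$ given by the proof is small. For $n=2$, a different method comes close to the upper bound
in \eqref{eq:main}. It involves no iteration: the inner function is the lift of a fibration
of a compact ball quotient, found by Livn\'e \cite{Li1981}.

\begin{theorem}\label{thm:two}
There are an inner function $f$ in $\BB_2$ and a constant $K$ such that $f\in\B^p_s$ whenever
$0<s\leq6/13-Kp$, and
\begin{equation}\label{eq:lyap}
  \lim_{r\to1^-}\frac{\log(1-\abs{f(r\zeta)})}{\log(1-r)}=\frac6{13},\quad\text{a.e. }\zeta\in S.
\end{equation}
Consequently, $6/13\leq\sup_{p>0}s_2(p)\leq1/2$.
\end{theorem}

The construction behind Theorem~\ref{thm:main} also shows that Henkin's theorem fails for small H\"older exponents.

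\begin{theorem}\label{thm:holder}
Let $n\geq2$ and $0<\varepsilon<1$. There is $f\in\H(\BB)$, H\"older continuous of order $\alpha_n$ on
$\overline\BB$, such that $f(0)=0$, $\abs f\leq1$, and
$\sigma(\{\zeta\in S:\abs{f(\zeta)}=1\})\geq1-\varepsilon$.
\end{theorem}

A measure on $S$ is pluriharmonic if its Poisson integral is pluriharmonic. Such measures have Hausdorff dimension at least
$2n-2$, see \cite[Section~4.1]{Do2024}. It turns out that even positive ones need not have the full dimension $2n-1$.

\begin{corollary}\label{cor:dim}
For every $n\geq2$ there is a pluriharmonic probability measure on $S$ which is carried by a set of
Euclidean Hausdorff dimension at most $2n-1-\alpha_n$. For $n=2$ this bound can be lowered to $33/13$.
\end{corollary}

The exact value of $s_n(p)$ remains open. We do not know whether the factor $\log^2n$ is needed, or whether $6/13$ is
optimal. The proofs follow in the order of the statements.

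\section{Proof of Proposition~\ref{prop:weight}}

If $\zeta\in S$ is fixed and $G$ is a polynomial, we write $G(\zeta+\xi)=\sum_kG_k(\xi)$ for $\xi\perp\zeta$,
where $G_k$ is homogeneous of degree $k$. By Cauchy's estimate on the sphere $\abs\xi^2=k/a$, a bound
$\abs{G(\zeta+\xi)}\leq Me^{a\abs\xi^2/2}$ on $\zeta^\perp$ implies
\begin{equation}\label{eq:cauchy}
  \abs{G_k(\xi)}\leq M(ea/k)^{k/2}\abs\xi^k,\quad k\geq1.
\end{equation}
If $G$ is homogeneous of degree $d$ and $\abs G\leq1$ on $S$, then this applies with $M=1$ and $a=d$.

We start with the unweighted case. The argument, which compares \v Sid\'ak's inequality with a small ball
estimate, is due to Gluskin \cite{Gl1989}.

\begin{lemma}\label{lemma:rw}
For $n\geq2$ and $d\in\N$ there is a homogeneous polynomial $P$ of degree $d$ such that $\abs P\leq1$ on $S$ and
$\int_S\abs P^2\,d\sigma\geq\kappa$.
\end{lemma}

\begin{proof}
Give $\PP^{n-1}$ the metric $\arccos\abs{\ip\zeta\eta}$, in which a ball of radius $\vartheta$ has normalized measure
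$\sin^{2n-2}\vartheta$. Let $\eta_1,\dotsc,\eta_M\in S$ represent a maximal $1/(6\sqrt d)$-separated set.
Comparison of volumes gives $M\leq(150d)^{n-1}$.

Suppose that $G$ is homogeneous of degree $d$, and $\sup_S\abs G=\abs{G(\zeta)}=1$. Some $\eta_i$ is a multiple
of $\zeta+\xi$, where $\xi\perp\zeta$ and $\abs\xi\leq1/(5\sqrt d)$. Since $(e/k)^{k}\leq e$, \eqref{eq:cauchy} gives
$\abs{G(\eta_i)}\geq e^{-1/50}(1-\sqrt e/4)\geq1/2$. Hence
\begin{equation}\label{eq:net}
  \sup_S\abs G\leq2\max_i\abs{G(\eta_i)}
\end{equation}
for all homogeneous polynomials $G$ of degree $d$.

These polynomials form a subspace of $L^2(\sigma)$ of dimension $m\geq(d/n)^{n-1}$. Let $e_1,\dotsc,e_m$ be an
orthonormal basis, so that $\sum\abs{e_j}^2=m$ on $S$ by unitary invariance. Put $G=m^{-1/2}\sum g_je_j$, where the $g_j$
are independent complex Gaussian variables with $\E\abs{g_j}^2=1$. Each $G(\eta_i)$ has the distribution of $g_1$.
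Define $t>0$ by $e^{t^2}=8(150n)^{n-1}$. Then $e^{t^2}\geq8M/m$ and $t^2\leq9n\log n$.

\v Sid\'ak's inequality \cite{S1967} states that, for centered jointly Gaussian real variables $X_i$,
the probability that all $\abs{X_i}\leq t$ is at least the product of the individual probabilities.
Therefore the real and imaginary parts of all $G(\eta_i)$ lie in $[-t,t]$ with probability at least
\begin{equation*}
  (1-e^{-t^2})^{2M}\geq\exp(-4Me^{-t^2})\geq e^{-m/2}.
\end{equation*}
The probability that $\int_S\abs G^2d\sigma\leq1/4$ is at most
$e^{3m/4}\,\E\exp(-3\sum\abs{g_j}^2)=e^{3m/4}4^{-m}$, which is less than $e^{-m/2}$. By \eqref{eq:net}, some realization
satisfies $\sup_S\abs G^2\leq8t^2$ and $\int_S\abs G^2d\sigma>1/4$. Take $P=G/(\sqrt8\,t)$.
\end{proof}

The rest of the proof approximates the product of $P$ and a regularization of $V$ by a holomorphic polynomial.

\subsection{Regularization of the weight}

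Let $L=129N$, $\ell=200nN$, and
\begin{equation*}
  J(\lambda)=\Big(\frac1L\sum_{j=0}^{L-1}\lambda^j\Big)^{n+1},\qquad J_\eta(z)=J(\ip z\eta),\quad\eta\in S.
\end{equation*}
The degree of $J$ is at most $\ell$. The number $Z=\int_S\abs{J_\eta(\zeta)}^2d\sigma(\eta)$ does not depend on $\zeta\in S$. Define
\begin{equation*}
  W(\zeta)=\frac1Z\int_SV(\eta)\abs{J_\eta(\zeta)}^2\,d\sigma(\eta),\quad\zeta\in S.
\end{equation*}
We claim that
\begin{equation}\label{eq:VW}
  V/16\leq W\leq16\,V .
\end{equation}

Under the probability measure $Z^{-1}\abs{J_\eta(\zeta)}^2d\sigma(\eta)$, the variable $\lambda=\ip\zeta\eta$ has a distribution
$\nu$ proportional to $\abs{J(\lambda)}^2(1-\abs\lambda^2)^{n-2}dm_2(\lambda)$, where $m_2$ is area measure on $\D$.
On the disc of center $1-1/(2L)$ and radius $1/(4L)$ we have $\abs J\geq2^{-n-1}$ and $1-\abs\lambda^2\geq1/(4L)$. Thus
\begin{equation*}
  \int_\D\abs J^2(1-\abs\lambda^2)^{n-2}\,dm_2\geq\frac\pi4\,(16L)^{-n}.
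\end{equation*}
Put $x=L\abs{1-\lambda}$. Then $\abs J\leq(2/x)^{n+1}$ and $1-\abs\lambda^2\leq2x/L$, and polar coordinates centered at $1$ give
\begin{equation*}
  \int_{\D\cap\{x>128\}}x^2\abs J^2(1-\abs\lambda^2)^{n-2}\,dm_2
  \leq\pi\Big(\frac8L\Big)^n\int_{128}^\infty\frac{dx}{x^{n+1}}=\frac\pi n\,(16L)^{-n}.
\end{equation*}
Hence $\int x^2d\nu\leq128^2+2\leq129^2$, and so $\int(1+N\abs{1-\lambda})^2d\nu\leq4$. Now the upper bound in \eqref{eq:VW}
follows from \eqref{eq:weight}, and the lower bound from \eqref{eq:weight} and Jensen's inequality.

For fixed $\zeta\in S$, consider the polynomial
\begin{equation}\label{eq:G}
  G(z)=\frac1Z\int_SV(\eta)\,\overline{J_\eta(\zeta)}\,J_\eta(z)\,d\sigma(\eta).
\end{equation}
Its degree is at most $\ell$, and $G(\zeta)=W(\zeta)$. The Cauchy--Schwarz inequality, \eqref{eq:weight} and \eqref{eq:VW} yield
\begin{equation*}
  \abs{G(\eta)}\leq\big(W(\eta)W(\zeta)\big)^{1/2}\leq32\big(1+N\abs{1-\ip\eta\zeta}\big)W(\zeta),\quad\eta\in S.
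\end{equation*}
Let $z=\zeta+\xi$ with $\xi\perp\zeta$, and let $r=1/\abs z$. Since $1+\abs w\leq\sqrt2\,\abs{1+w}$ for $\re w\geq0$, the function
\begin{equation*}
  \lambda\mapsto\frac{\lambda^\ell\,G(rz/\lambda)}{1+N(1-r\lambda)}
\end{equation*}
is bounded by $46\,W(\zeta)$ on $\partial\D$. It is holomorphic on $\overline\D$, and evaluation at $\lambda=r$ gives
\begin{equation}\label{eq:growth}
  \abs{G(\zeta+\xi)}\leq46\,W(\zeta)(1+\abs\xi^2)^{\ell/2}(1+N\abs\xi^2)\leq46\,W(\zeta)\,e^{\ell\abs\xi^2}.
\end{equation}

\subsection{Multiplication by the weight}

Let $d=10^{11}n^5N$, and let $P$ be any homogeneous polynomial of degree $d$ with $\abs P\leq1$ on $S$.
We use the Fischer inner product $\ip\cdot\cdot_F$, for which the monomials are orthogonal and $\nm{z^\beta}_F^2=\beta!$.
It is unitarily invariant. If $G$ is a polynomial of degree at most $\ell$, with homogeneous parts $G^{(j)}$, set
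\begin{equation*}
  (G^\star P)(z)=\frac1{d!}\sum_{j=0}^\ell\big\langle P,\;G^{(j)}\,\ip{\,\cdot\,}{z}^{d-j}\big\rangle_F .
\end{equation*}
(This is the adjoint of multiplication by $G$ in the Drury--Arveson space.) It is a holomorphic polynomial in $z$ whose
monomials have degree between $d-\ell$ and $d$, and it is linear in $P$ and conjugate linear in $G$.

Fix $\zeta\in S$, and choose unitary coordinates $(x_1,x')$ in which $\zeta=(1,0)$. Then
$P=\sum_kx_1^{d-k}P_k(x')$ and $\sum_jG^{(j)}x_1^{d-j}=\sum_kx_1^{d-k}G_k(x')$. Consequently,
\begin{equation}\label{eq:expansion}
  (G^\star P)(\zeta)=P(\zeta)\overline{G(\zeta)}+\sum_{k=1}^\ell\frac{(d-k)!}{d!}\,\ip{P_k}{G_k}_F .
\end{equation}
On homogeneous polynomials of degree $k$ in $n-1$ variables, the Fischer product equals the $L^2$ product of the
unit sphere of $\C^{n-1}$ multiplied by $(n-1)n\dotsm(n+k-2)$. This factor is at most $k!\,n^k$.

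Define the polynomial
\begin{equation*}
  TP=\frac1Z\int_SV(\eta)\,J_\eta\cdot(J_\eta^\star P)\,d\sigma(\eta).
\end{equation*}
Its monomials have degree between $d-\ell\geq N$ and $d+\ell\leq AN$. Moreover $TP(\zeta)=(G^\star P)(\zeta)$, where $G$ is given
by \eqref{eq:G}. By \eqref{eq:cauchy}, \eqref{eq:growth} and the inequality $\binom dk\geq(d/k)^k$, the $k$th term of the
sum in \eqref{eq:expansion} has modulus at most
\begin{equation*}
  \Big(\frac{nk}d\Big)^k\Big(\frac{ed}k\Big)^{k/2}46\,W(\zeta)\Big(\frac{2e\ell}k\Big)^{k/2}
  \leq46\,W(\zeta)\Big(4n\sqrt{\ell/d}\,\Big)^k .
\end{equation*}
Since $4n\sqrt{\ell/d}\leq1/(5000n)$, summation gives
\begin{equation}\label{eq:TP}
  \abs{TP-WP}\leq\frac W{50n}\leq\frac{\sqrt\kappa}2\,W\quad\text{on }S.
\end{equation}

Now take $P$ from Lemma~\ref{lemma:rw}, let $\mathcal U$ be a Haar distributed unitary map of $\C^n$, and put
$Q=T(P\circ\mathcal U)/32$. By \eqref{eq:VW} and \eqref{eq:TP} we have $\abs Q\leq W/16\leq V$, which proves~(i).
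Replacing $\mathcal U$ by $e^{it/d}\mathcal U$ gives~(ii). Finally $\E\abs{P(\mathcal U\zeta)}^2\geq\kappa$, and hence
\begin{equation*}
  \big(\E\abs{Q(\zeta)}^2\big)^{1/2}\geq\frac{\sqrt\kappa}{64}\,W(\zeta)\geq2^{-10}\sqrt\kappa\,V(\zeta).
\end{equation*}
This is (iii).

\section{Proof of Theorem~\ref{thm:main}}

Two standard lemmas are needed. The first is a version of a result of Ahern \cite{A1979}.

\begin{lemma}\label{lemma:ahern}
A non-constant inner function $f$ belongs to $\B^p_s$ if and only if $I_p(r,f)=O\big((1-r)^{ps}\big)$.
\end{lemma}

\begin{proof}
The condition is sufficient by \eqref{eq:pick}. Conversely, let $f\in\B^p_s$ and $\delta_j=2^{-j}(1-r)$. Since $f$ is inner,
\begin{equation*}
  1-\abs{f(r\zeta)}\leq\sum_{j=1}^\infty\delta_j\sup_{0\leq t\leq1-\delta_j}\Big|\frac d{dt}f(t\zeta)\Big|,\quad\text{a.e. }\zeta\in S.
\end{equation*}
By the Hardy--Littlewood maximal theorem, applied to the derivatives of the slice functions $\lambda\mapsto f(\lambda\zeta)$, the
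$j$th term has $L^p(\sigma)$ quasi-norm $O(\delta_j^s)$. Add these quasi-norms if $p\geq1$, and their $p$th powers if $p<1$.
\end{proof}

For $s\in\R$ define the spherical function
\begin{equation*}
  \phi_s(z)=\int_S\left(\frac{1-\abs z^2}{\abs{1-\ip z\zeta}^2}\right)^sd\sigma(\zeta),\quad z\in\BB.
\end{equation*}
It is positive and radial, $\phi_s(0)=1$, and $\Delta\phi_s=s(s-n)\phi_s$; see \cite[Section~4.2]{R1980}.
We write $\phi_s(r)$ for its value on $\abs z=r$. The quotient in the integrand is at least $(1-r)/2$, and so
\begin{equation}\label{eq:phi}
  \phi_s(r)\geq\Big(\frac{1-r}2\Big)^s\quad(s\geq0),\qquad\phi_s(r)\leq\Big(\frac{1-r}2\Big)^s\quad(s\leq0).
\end{equation}

\begin{lemma}\label{lemma:sturm}
If $g\in C^2(\BB)$ is real and $\Delta g\geq s(s-n)g$, then
\begin{equation*}
  \int_Sg(r\zeta)\,d\sigma(\zeta)\geq g(0)\,\phi_s(r),\quad0<r<1.
\end{equation*}
The same holds with both inequalities reversed.
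\end{lemma}

\begin{proof}
The spherical mean $M$ of $g$ satisfies the same differential inequality. Green's formula for the invariant metric, applied to
$\phi_s\Delta M-M\Delta\phi_s\geq0$ in $r\BB$, gives $\phi_sM'-M\phi_s'\geq0$ at $r$. Thus $M/\phi_s$ is non-decreasing.
For the last statement, replace $g$ by $-g$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(i)}\label{sec:iteration}

The construction is modeled on the pluriharmonic Riesz products of Aleksandrov and Doubtsov \cite{Al1984,Do1998}.
Proposition~\ref{prop:weight} lets us run it with degrees which grow by the fixed factor $A$. Define $\theta$ and $\alpha$ by
\begin{equation*}
  \theta=1-\frac{2^{-20}\kappa}{2000}=A^{-\alpha/2}.
\end{equation*}
Since $\log A\leq45\log n$, we have $\alpha_n\leq\alpha<1$ for a suitable absolute constant $c>0$.

Let $F_0$ be a polynomial whose real part is positive on $\overline\BB$. Choose $N_0\in\N$ so large that $\re F_0>0$ for
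$\abs z<1+1/N_0$, and put $N_k=A^kN_0$ and $R_k=1+1/N_k$. We construct polynomials $F_k$ such that
\begin{equation}\label{eq:positive}
  U_k=\re F_k>0\quad\text{in }R_k\BB .
\end{equation}
Suppose that $F_k$ is given. By \eqref{eq:h1}, Proposition~\ref{prop:weight} applies with $N=N_k$ and $V=U_k$.
Let $Q$ be the resulting random polynomial, and put $x=\re Q(\zeta)/(10\,U_k(\zeta))$ for $\zeta\in S$. Then $\abs x\leq1/10$,
$\E x=0$, and $\E x^2\geq2^{-20}\kappa/200$. Since $\sqrt{1+x}\leq1+x/2-x^2/10$ for $\abs x\leq1/10$, we obtain
\begin{equation}\label{eq:gain}
  \E\big(U_k(\zeta)+\re Q(\zeta)/10\big)^{1/2}\leq\theta\,U_k(\zeta)^{1/2}.
\end{equation}
By Fubini's theorem there is a realization $Q_k$ of $Q$ such that $F_{k+1}=F_k+Q_k/10$ satisfies
\begin{equation}\label{eq:decay}
  \int_SU_{k+1}^{1/2}\,d\sigma\leq\theta\int_SU_k^{1/2}\,d\sigma.
\end{equation}

To verify \eqref{eq:positive} for $F_{k+1}$, fix $\zeta\in S$. The polynomial $\lambda^{N_{k+1}}Q_k(\zeta/\lambda)$ is dominated
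on $\partial\D$, and hence in $\D$, by the harmonic function $U_k(\overline\lambda\zeta)$. Taking $\lambda=1/R_{k+1}$ and
using \eqref{eq:h2}, we get
\begin{equation*}
  \abs{Q_k(R_{k+1}\zeta)}\leq e\,U_k(\zeta/R_{k+1})\leq5\,U_k(R_{k+1}\zeta).
\end{equation*}
Thus $U_{k+1}$ is positive on the boundary of $R_{k+1}\BB$, and therefore inside.

Likewise, the polynomial $\lambda^{-N_k}Q_k(\lambda\zeta)$ is dominated by $U_k(\lambda\zeta)$ in $\D$. Hence
\begin{equation}\label{eq:inside}
  \abs{Q_k(z)}\leq\abs z^{N_k}U_k(z),\qquad U_{k+1}(z)\leq\big(1+\abs z^{N_k}/10\big)U_k(z),\quad z\in\BB.
\end{equation}
It follows that $F_k$ converges locally uniformly to some $F\in\H(\BB)$, and
\begin{equation}\label{eq:approx}
  \abs{F(z)-F_0(z)}\leq U_0(z)\Big(\prod_{k=0}^\infty\big(1+\abs z^{N_k}/10\big)-1\Big).
\end{equation}
The function $U=\re F$ is non-negative and $U(0)=U_0(0)$, so $U>0$ in $\BB$.

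Let $r_k=1-1/N_k$. By \eqref{eq:inside} and \eqref{eq:h2},
\begin{equation*}
  U(r_k\zeta)\leq2\,U_k(r_k\zeta)\leq6\,U_k(\zeta),\quad\zeta\in S.
\end{equation*}
The spherical means of the superharmonic function $U^{1/2}$ are non-increasing. Thus \eqref{eq:decay} gives
\begin{equation*}
  \int_SU(r\zeta)^{1/2}\,d\sigma(\zeta)\leq C\theta^k\leq C'(1-r)^{\alpha/2},\quad r_k\leq r\leq r_{k+1},
\end{equation*}
with constants independent of $k$. The function $f=(F-1)/(F+1)$ maps $\BB$ into $\D$, and $1-\abs f^2\leq4U$. Therefore
$I_{1/2}(r,f)=O((1-r)^{\alpha/2})$. In particular $f$ is inner, and it is non-constant since $\abs{f(0)}<1$.

Finally, let $g:\BB\to\D$ be holomorphic. Taylor polynomials of dilates show that $(1+g)/(1-g)$ is a locally uniform limit of
admissible polynomials $F_0$. By \eqref{eq:approx}, $F\to F_0$ locally uniformly as $N_0\to\infty$. This proves~(i).

\subsection{Proof of Theorem~\ref{thm:main}(ii)}

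We may assume that $\gamma_n<\gamma<n/2$, so that $\lambda=\gamma(n-\gamma)>1/4$. The bottom of the spectrum of $-\Delta_\D$ is $1/4$.
Hence there is $\rho$ with $\abs{f(0)}<\rho<1$ such that the first Dirichlet eigenvalue of $-\Delta_\D$ in $\rho\D$ is at most $\lambda$.
Let $\psi$ be the positive eigenfunction with maximum one, extended by zero to $\D$.

For $\varepsilon>0$ choose a smooth convex function $\chi$ with $\chi(x)=0$ for $x\leq\varepsilon/2$, and $\chi(x)=x-\varepsilon$ for
$x\geq2\varepsilon$. Then $\psi_\varepsilon=\chi\circ\psi+\varepsilon$ is smooth in $\D$, $\psi_\varepsilon\geq\psi$, and
\begin{equation*}
  \Delta_\D\psi_\varepsilon\geq-\lambda\,\chi'(\psi)\,\psi\geq-\lambda\psi_\varepsilon .
\end{equation*}
By \eqref{eq:chain}, $\Delta(\psi_\varepsilon\circ f)\geq-\lambda\,\psi_\varepsilon\circ f$. Apply Lemma~\ref{lemma:sturm} with $s=\gamma$,
and let $\varepsilon\to0$. In view of \eqref{eq:phi}, we obtain
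\begin{equation*}
  \sigma\big(\{\zeta:\abs{f(r\zeta)}<\rho\}\big)\geq\int_S\psi(f(r\zeta))\,d\sigma(\zeta)\geq\psi(f(0))\Big(\frac{1-r}2\Big)^\gamma .
\end{equation*}

\subsection{Proof of \eqref{eq:main} and of Theorem~\ref{thm:main}(iii)}

We have $I_p\leq I_{1/2}^{2p}$ for $p\leq1/2$, and $I_p\leq I_{1/2}$ for $p\geq1/2$. The lower bound in \eqref{eq:main} therefore follows
from (i) and Lemma~\ref{lemma:ahern}. By (ii) and the same lemma,
\begin{equation}\label{eq:upper}
  p\,s_n(p)\leq\gamma_n\leq\frac1{2n},\quad0<p<\infty,
\end{equation}
which gives the upper bound for $p\geq1/2$.

Let $p<1/2$, and let $\psi$ be the spherical function $\phi_p$ of the disc. Then $\psi(w)\leq C_p(1-\abs w^2)^p$, because $2p<1$.
For any holomorphic $f:\BB\to\D$, \eqref{eq:chain} gives
\begin{equation*}
  \Delta(\psi\circ f)\geq-p(1-p)\,\psi\circ f\geq\frac pn\Big(\frac pn-n\Big)\psi\circ f.
\end{equation*}
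By Lemma~\ref{lemma:sturm} and \eqref{eq:phi}, $I_p(r,f)$ is bounded below by a positive multiple of $(1-r)^{p/n}$.
Hence $s_n(p)\leq1/n$, and \eqref{eq:main} is proved.

If $f$ is one of the functions in (i) and $1\leq p<1+\alpha_n/2$, then $\abs{\nabla f}\in L^p(\BB)$ by \eqref{eq:pick}. Conversely, suppose that $f$
is inner and non-constant, and $\abs{\nabla f}\in L^p(\BB)$ for some $p>1$. The spherical means of $\abs{\nabla f}^p$ are non-decreasing, so
$f\in\B^p_{1-1/p}$. Now \eqref{eq:upper} yields $p-1\leq\gamma_n$, which proves~(iii).

\section{Proof of Theorem~\ref{thm:two}}

Let $X$ be the projective plane blown up at four points in general position. Denote the exceptional curves by $E_1,\dotsc,E_4$, and the
strict transforms of the six lines through pairs of these points by $L_{ij}$. We use the following case of the uniformization theorem of
Deligne and Mostow \cite{DM1986}, which corresponds to the weights $(4,4,4,4,2)/9$; see also \cite{Tr2016}.

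\begin{theoremA}
There are a discrete cocompact group $\Gamma$ of automorphisms of $\BB_2$, and a holomorphic map $\Pi:\BB_2\to X$ which identifies $X$
with $\BB_2/\Gamma$. The map $\Pi$ is ramified to order $9$ over each $L_{ij}$, to order $3$ over each $E_i$, and nowhere else.
\end{theoremA}

The map $f$ defined below is due to Livn\'e \cite{Li1981}, see also \cite{De2011}. Our contribution is to read off its boundary behavior
from two intersection numbers.

\subsection{The function}

The pencil of conics through the four points defines a holomorphic map $\Phi:X\to\PP^1$. It has three singular fibers,
\begin{equation*}
  L_{12}+L_{34},\qquad L_{13}+L_{24},\qquad L_{14}+L_{23},
\end{equation*}
which we place over $0$, $1$ and $\infty$. Let $\Psi:\D\to\PP^1=\D/\Lambda$ be the quotient map of the Fuchsian triangle group $\Lambda$ of
type $(9,9,9)$, ramified over the same three points.

The divisors of $\Phi\circ\Pi$ over $0$, $1$ and $\infty$ are divisible by $9$. Hence the equation
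\begin{equation}\label{eq:deff}
  \Psi\circ f=\Phi\circ\Pi
\end{equation}
has a holomorphic solution near each point of $\BB_2$. Since $\Phi\circ\Pi$ is non-constant, two solutions on a connected open set differ by a unique
element of $\Lambda$. The germs of solutions thus form a covering space of the simply connected ball, and \eqref{eq:deff} has a holomorphic
solution $f:\BB_2\to\D$. For the same reason there is a homomorphism $h:\Gamma\to\Lambda$ with $f\circ g=h(g)\circ f$ for $g\in\Gamma$.
In particular, $\abs{Df}$ is $\Gamma$-invariant.

\subsection{The mean value of $\abs{Df}^2$}

By Selberg's lemma we may choose torsion-free subgroups of finite index $\Lambda_0\subset\Lambda$ and $\Gamma_0\subset h^{-1}(\Lambda_0)$.
Then $Y=\BB_2/\Gamma_0$ is a compact complex manifold, $\Pi$ induces a finite map $q:Y\to X$, and $f$ induces a holomorphic map $Y\to\D/\Lambda_0$. Put
\begin{equation*}
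  \omega=-\frac i{2\pi}\,\partial\overline\partial\log(1-\abs z^2),\qquad
  \omega_\D=-\frac i{2\pi}\,\partial\overline\partial\log(1-\abs w^2).
\end{equation*}
The canonical classes of $Y$ and $\D/\Lambda_0$ are represented by $3\omega$ and $2\omega_\D$, respectively.

Let $H$ be the class in $X$ of a general line, and let $E=E_1+\dotsb+E_4$. Then $H^2=1$, $H\cdot E=0$ and $E^2=-4$. The canonical class of $X$ is
$-3H+E$, the sum of the curves $L_{ij}$ has class $6H-3E$, and a fiber of $\Phi$ has class $\mathcal F=2H-E$. By the Hurwitz formula,
$3[\omega]=q^*\mathcal K$, where
\begin{equation*}
  \mathcal K=-3H+E+\frac89(6H-3E)+\frac23E=\frac73H-E.
\end{equation*}
In the same way, $2[\omega_\D]$ is the pull-back of a class of degree $-2+3\cdot\frac89=\frac23$ on $\PP^1$. Hence \eqref{eq:deff} gives
$3[f^*\omega_\D]=q^*\mathcal F$. We compute
\begin{equation*}
  \mathcal K^2=\frac{49}9-4=\frac{13}9,\qquad\mathcal K\cdot\mathcal F=\frac{14}3-4=\frac23 .
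\end{equation*}
The identity $2f^*\omega_\D\wedge\omega=\abs{Df}^2\omega^2$ is immediate at the origin, and holds everywhere by invariance. Therefore
\begin{equation}\label{eq:mean}
  \frac{\int_Y\abs{Df}^2\,\omega^2}{\int_Y\omega^2}=\frac{2\,\mathcal K\cdot\mathcal F}{\mathcal K^2}=\frac{12}{13}.
\end{equation}

\subsection{Boundary behavior}

The operator $\Delta$ is a constant multiple of the Laplace--Beltrami operator of $(Y,\omega)$. By \eqref{eq:mean}, the equation
$\Delta v=\abs{Df}^2-12/13$ has a smooth real solution on $Y$. We lift it to $\BB_2$, where $v$ and $\abs{\widetilde\nabla v}$ are bounded.
Define $u$ by
\begin{equation}\label{eq:defu}
  1-\abs{f(z)}^2=(1-\abs z^2)^{6/13}\,e^{u(z)-v(z)}.
\end{equation}
Since $\Delta\log(1-\abs f^2)=-\abs{Df}^2$ and $\Delta\log(1-\abs z^2)=-2$, we have $\Delta u=0$. The invariant gradients of these two
logarithms have length at most one. Thus $\abs{\widetilde\nabla u}^2\leq2K$ for some constant $K$.

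We can now argue as in Makarov's estimate for Bloch functions \cite{M1985}. For $t\in\R$ and $s=-Kt^2$,
\begin{equation*}
  \Delta e^{tu}=t^2\abs{\widetilde\nabla u}^2e^{tu}\leq s(s-2)\,e^{tu}.
\end{equation*}
Lemma~\ref{lemma:sturm} and \eqref{eq:phi} imply
\begin{equation}\label{eq:makarov}
  \int_Se^{tu(r\zeta)}\,d\sigma(\zeta)\leq e^{tu(0)}\Big(\frac2{1-r}\Big)^{Kt^2}.
\end{equation}
Taking $t=p$ and using \eqref{eq:defu}, we find that $I_p(r,f)=O\big((1-r)^{p(6/13-Kp)}\big)$. For small $p$ this tends to zero, so $f$ is inner.
By Lemma~\ref{lemma:ahern}, $f\in\B^p_s$ for $0<s\leq6/13-Kp$.

Let $\varepsilon>0$ and $r_j=1-2^{-j}$. By \eqref{eq:makarov}, with small $t$ of both signs, the measures of the sets
$\{\zeta\in S:\abs{u(r_j\zeta)}>\varepsilon j\}$ decrease geometrically. The Borel--Cantelli lemma shows that $u(r_j\zeta)/j\to0$ for a.e. $\zeta$.
Since $\abs{\widetilde\nabla u}$ is bounded, $u(r\zeta)-u(r_j\zeta)$ is uniformly bounded for $r_j\leq r\leq r_{j+1}$. Now \eqref{eq:lyap} follows from
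\eqref{eq:defu}. The bound $s_2(p)\leq1/2$ is contained in \eqref{eq:main}.

\section{Proof of Theorem~\ref{thm:holder}}

We repeat the construction of Section~\ref{sec:iteration} with $F_0=1$ and with the truncated weights
\begin{equation*}
  V_k=\min\{U_k,\tau_k\},\qquad\tau_k=\varepsilon^{-2}\theta^{2k}.
\end{equation*}
They satisfy \eqref{eq:weight} with $N=N_k$. The proof of \eqref{eq:positive} is unchanged, since we still have $\abs{Q_k}\leq U_k$ on $S$.
Only the choice of the realization $Q_k$ is different.

Put $Y_k=\min\{1,(U_k/\tau_k)^{1/2}\}$ on $S$, and regard $Y_{k+1}$ as a function of the random polynomial $Q$. Then $\E Y_{k+1}\leq Y_k$ at every point.
This is trivial where $U_k\geq\tau_k$. At the other points $V_k=U_k$, and \eqref{eq:gain} applies. We can therefore choose the polynomials $Q_k$ so that
\begin{equation}\label{eq:bad}
  \sigma(\{U_k\geq\tau_k\})\leq\int_SY_k\,d\sigma\leq\int_SY_0\,d\sigma=\varepsilon,\quad k\in\N.
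\end{equation}

We have $\abs{Q_k}\leq\tau_k=\varepsilon^{-2}A^{-\alpha k}$ on $\overline\BB$. Since $\deg Q_k\leq N_{k+1}$, it follows that $\abs{Q_k}\leq e\tau_k$ in
$R_{k+1}\BB$, and so $\abs{\nabla Q_k}\leq eN_{k+1}\tau_k$ on $\overline\BB$. Thus $F_k\to F$ uniformly on $\overline\BB$, and
\begin{equation*}
  \abs{F(z)-F(z')}\leq C\sum_{k=0}^\infty A^{-\alpha k}\min\{1,A^k\abs{z-z'}\}\leq C'\abs{z-z'}^\alpha .
\end{equation*}
Moreover $F(0)=1$ and $\re F\geq0$. By \eqref{eq:bad}, the set of points of $S$ at which $U_k<\tau_k$ for infinitely many $k$ has measure at least
$1-\varepsilon$, and $\re F=0$ on this set. The function $f=(F-1)/(F+1)$ has the required properties.

\section{Proof of Corollary~\ref{cor:dim}}

Constants in this section may depend on $n$. Let $f\in\B^p_s$ be a non-constant inner function, where $p<1/2$, and let $0<t<s$. For $a\in\partial\D$,
the positive pluriharmonic function $U_a=(1-\abs f^2)/\abs{a-f}^2$ is the invariant Poisson integral of a pluriharmonic measure $\mu_a$, the Clark measure.
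We prove that, for a.e.~$a$, this measure is carried by a set of dimension at most $2n-1-t$.

Since $2(1-p)>1$, we have $\int_{\partial\D}U_a^{1-p}\abs{da}\leq C(1-\abs f^2)^p$. Let $r_j=1-2^{-j}$. By Lemma~\ref{lemma:ahern} and Fubini's theorem,
\begin{equation}\label{eq:clark}
  \sum_{j=1}^\infty2^{jpt}\int_SU_a(r_j\zeta)^{1-p}\,d\sigma(\zeta)<\infty,\quad\text{a.e. }a\in\partial\D.
\end{equation}
Fix such a point $a$. For $\delta=2^{-j}$, cover $S$ with bounded overlap by non-isotropic balls $\Omega=\{\eta\in S:\abs{1-\ip\eta{\zeta_\Omega}}<\delta\}$.
Their measure is comparable to $\delta^n$, and the Poisson representation gives $\mu_a(\Omega)\leq C\delta^nU_a(r_j\zeta)$ for $\zeta\in\Omega$.
Call $\Omega$ light if $\mu_a(\Omega)\leq\delta^{n-t}$, and heavy otherwise. Then
\begin{equation*}
  \sum_{\Omega\text{ light}}\mu_a(\Omega)\leq\delta^{-pt}\sum_\Omega\delta^n\Big(\frac{\mu_a(\Omega)}{\delta^n}\Big)^{1-p}
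  \leq C\,2^{jpt}\int_SU_a(r_j\zeta)^{1-p}\,d\sigma(\zeta).
\end{equation*}
By \eqref{eq:clark} and the Borel--Cantelli lemma, $\mu_a$ is carried by the set of points which lie in a heavy ball for all large $j$. There are at most
$C\delta^{t-n}$ heavy balls, and each of them is covered by $C\delta^{1-n}$ Euclidean balls of radius $\delta$. This set therefore has Hausdorff dimension at most $2n-1-t$.

Apply this to a function from Theorem~\ref{thm:main}(i), with $p=1/4$ and a sequence $t\to\alpha_n$. For $n=2$, apply it to the function of
Theorem~\ref{thm:two}, with sequences $p\to0$ and $t\to6/13$. Intersecting the carriers and normalizing $\mu_a$ completes the proof.

\end{document}
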